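# The scaling limit of ASEP with independent clocks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the coupling of ASEP height functions in which every point of the space–height lattice carries its own Poisson clocks. We prove that this coupling has a KPZ scaling limit and that the limit does not depend on the asymmetry. This solves a problem of Dauvergne and Zhang. The limit is a coalescing family of KPZ fixed points that is not driven by a single directed landscape. For ordered initial data we express it explicitly through independent landscapes.

**Contents.** 1. Introduction and main result. 2. Definitions, main result and basic lemmas. 3. Preliminaries. 4. Proof of Theorem 2.2. 5. Appendix.

## 1. Introduction and main result

### 1.1. Monotone couplings

A random evolution can usually be run from all initial conditions at once in several ways, and the choice may survive in the scaling limit. The simple random walk is the basic example. If one coin is tossed at each time and shared by all walkers, the limit consists of translates of a single Brownian motion. If each space-time point has its own coin, the walkers move independently until they meet and then stay together. The limit is now the Brownian web [Arr, TW, FINR]. Two of its paths can be described as follows. Run the lower path $X$, run an independent Brownian motion $Y$ from the upper starting point, and send $Y$ to $-\infty$ when it hits $X$. The upper path is $X\vee Y$.

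The same alternative arises when the walker is replaced by an interface. Fix $p\ge0$. The asymmetric simple exclusion process (ASEP) acts on paths $h:\mathbb Z\to\mathbb Z$ with steps $\pm1$. Each local maximum drops by $2$ at rate $p+1$, and each local minimum rises by $2$ at rate $p$. The case $p=0$ is TASEP. The rescaled height
$$
\mathfrak h^N_t(y)=N^{-1/2}\big[h_{2N^{3/2}t}(2Ny)+N^{3/2}t\big] \tag{1.1}
$$
converges as $N\to\infty$ to the KPZ fixed point [MQR, ACH2].

In the *basic coupling* the clocks are attached to the sites $x$. The joint limit of several interfaces is then governed by the directed landscape $\mathcal L$ [DOV, DV, ACH1]: an initial profile $f$ at time $s$ evolves to
$$
\mathcal L_{s,t}f(y)=\sup_{x\in\mathbb R}\,[f(x)+\mathcal L(x,s;y,t)].
$$
In the *independent-clock coupling* the clocks are attached to the pairs $(x,h(x))$. Two interfaces then share randomness only where they touch. Couplings of this kind are familiar from the study of mixing times [Lac].

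Dauvergne and Zhang [DZ] proved that the directed landscape is the only monotone coupling of KPZ fixed points that has independent increments and commutes with vertical shifts. They deduced that ASEP converges to it whenever the clocks repeat periodically along a suitable direction of the space–height lattice. The recent half-space and periodic landscapes [DZ2, ACS] also commute with vertical shifts. For independent clocks Dauvergne and Zhang predicted a different limit, driven by a three-dimensional noise, and they posed its construction as an open problem at the end of [DZ, Section 1.2]. We therefore ask:

*Does the independent-clock coupling have a scaling limit, and how can it be described?*

Tightness follows from the convergence of single interfaces, so the difficulty is to identify the joint law. To our knowledge this was not known even for two interfaces of TASEP.

Let $\mathcal F$ be the set of continuous $f:\mathbb R\to\mathbb R$ with $\sup_x f(x)/(1+|x|)<\infty$. Take $g\in\mathcal F$, a continuous function $F$ on $[0,\infty)\times\mathbb R$, and $t>0$, $y\in\mathbb R$. Put $t_i=i2^{-m}t$. To each sequence $x_0,\dots,x_{2^m}=y$ associate the sums
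$$
S_i=g(x_0)+\sum_{j=1}^i\mathcal L(x_{j-1},t_{j-1};x_j,t_j).
$$
For $\eta\ge0$, and with $\sup\emptyset=-\infty$, define
$$
\Gamma^\eta[g;F,\mathcal L](t,y)=\lim_{m\to\infty}\ \sup\big\{S_{2^m}:\ S_i\ge F_{t_i}(x_i)+\eta\ \text{ for }0\le i<2^m\big\}. \tag{1.2}
$$
The supremum decreases in $m$ by the reverse triangle inequality for $\mathcal L$. We write $\Gamma=\Gamma^0$. This is a last passage value in which a path is killed once its accumulated weight falls below $F$.

**Theorem 1.1.** *Fix $p\ge0$ and $f_1,\dots,f_n\in\mathcal F$. Run $n$ copies of ASEP in the independent-clock coupling. Suppose that their rescaled initial data converge locally uniformly to $f_1,\dots,f_n$ and are bounded above by $C(1+|x|)$. Then the rescaled heights converge jointly in law, locally uniformly on $[0,\infty)\times\mathbb R$. The law of the limit $(F^1,\dots,F^n)$ depends only on $f_1,\dots,f_n$, and in particular not on $p$.*

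*If $f_1\le\dots\le f_n$, the limit can be built from independent directed landscapes $\mathcal L^1,\dots,\mathcal L^n$ by*
$$
F^1_t=\mathcal L^1_{0,t}f_1,\qquad F^k_t(y)=F^{k-1}_t(y)\vee\Gamma[f_k;F^{k-1},\mathcal L^k](t,y). \tag{1.3}
$$

**Remark 1.2.** Formula (1.3) is the interface version of $X\vee Y$. It shows that the limit is not the landscape coupling. Take $f_1=0$ and $f_2=a>0$, and let $G=\mathcal L^2_{0,t}f_2(y)$. Then $G$ is independent of $F^1$, has the law of $F^2_t(y)$, and satisfies $F^2_t(y)\le F^1_t(y)\vee G$. Hence $F^2_t(y)=F^1_t(y)$ with positive probability. Also $F^2_t(y)-G\to0$ in probability as $a\to\infty$, so distant interfaces become independent.

**Remark 1.3.** Theorem 2.2 below constructs the limit simultaneously for all initial profiles and starting times.

Our use of the top interface is inspired by Dimitrov and Matetski [DM], who showed that the law of a Brownian Gibbsian line ensemble is determined by the law of its top curve. They add one curve at a time, exploit the fact that a curve feels its neighbor only on contact, and examine an unseen curve through the probability that a Brownian curve avoids it. Our interfaces are not Gibbsian, and no theorem of [DM] applies to them, but our proof has some similar features.

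For ordered interfaces, we show that away from its lower neighbor an interface is driven by a fresh landscape. This places it between two killed last passage values. The gap between them is closed using only the known law of the top interface.

General interfaces cross, and near a crossing point they have no fixed order. We compare two subsequential limits by exchanging them on one thin time strip after another. The future of the system acts as a locally Brownian barrier. The main estimate says that this barrier is very unlikely to graze an interface at a crossing point while avoiding it nearby.

The strip-by-strip exchange and the use of jointly stationary data come from [DZ]. The device of identifying two ordered random variables with the same law is used there and in [ACH2].

### 1.2. Outline of the paper

Section 2 contains the definitions, the general form of the main result and three lattice lemmas. Section 3 records the results we quote and two auxiliary lemmas. The main result is proved in Section 4, and the lattice lemmas in Section 5.

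## 2. Definitions, main result and basic lemmas

### 2.1. The two couplings

A *path* is a function $h:\mathbb Z\to\mathbb Z$ with steps $\pm1$. The *down update* at $x$ replaces $h(x)$ by $\max(h(x-1),h(x+1))-1$. The *up update* replaces it by $\min(h(x-1),h(x+1))+1$.

A *field of site clocks* $\omega$ consists of independent Poisson processes $\omega^-(x)$ and $\omega^+(x)$ of rates $p+1$ and $p$. The *$\omega$-evolution* applies the down and up updates at $x$ when these clocks ring. Let $d_\omega(x,s;y,t)$ be the height at $(t,y)$ of the $\omega$-evolution started from $-|\cdot-x|$ at time $s$. Every $\omega$-evolution satisfies
$$
h_t(y)\ge h_s(x)+d_\omega(x,s;y,t). \tag{2.1}
$$

In the independent-clock coupling we use paths with $h(x)+x$ even, and independent Poisson processes $Q^\mp(x,k)$ of the same rates, for $x+k$ even. A path is updated at $x$ when $Q^\mp(x,h(x))$ rings. We call the resulting trajectory a *sheet*. Each sheet is an ASEP.

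Inspection of a single update shows that both couplings preserve the order of paths. When $p=0$ both also preserve maxima.

From now on a superscript $N$ indicates the scaling (1.1), with linear interpolation in space. For $d^N_\omega$ the centering term is $N^{3/2}(t-s)$. For $f\in\mathcal F$, we write $f^N\to f$ if the rescaled paths $f^N$ converge locally uniformly to $f$ and are bounded above by $C(1+|x|)$ uniformly in $N$. The smallest path above $f$ gives such an approximation, and this choice preserves order and maxima.

**Definition 2.1.** For rational $x,a,s$, start a sheet at rescaled time $s$ from the highest path of the form $k-|\cdot-\lfloor2Nx\rfloor|$ whose rescaled apex height is at most $a$. Denote its rescaled height at $(t,y)$ by $\mathcal W^N(x,a,s;y,t)$. We regard $\mathcal W^N$ as a family of random continuous functions of $y$, indexed by rational $x,a$ and $s<t$. It carries the product of the locally uniform topologies.

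Given any such family $\mathcal W$ and any $f:\mathbb R\to[-\infty,\infty)$, put
$$
\mathcal K_{s,t}f(y)=\sup\{\mathcal W(x,a,s;y,t):\ x,a\in\mathbb Q,\ a<f(x)\}. \tag{2.2}
$$
By definition $\mathcal K_{s,t}$ commutes with suprema of functions.

### 2.2. Main result

**Theorem 2.2.** *There is a random field $\mathcal W$ such that $\mathcal W^N\Rightarrow\mathcal W$ for every $p\ge0$. It has the following properties, for rational times.*

1. *For $f\in\mathcal F$, the function $\mathcal K_{s,t}f$ has the law of $\mathcal L_{s,t}f$.*
2. *The operators associated with disjoint time intervals are independent. Almost surely $\mathcal K_{r,t}\mathcal K_{s,r}=\mathcal K_{s,t}$ for $s<r<t$.*
3. *If $f^N\to f\in\mathcal F$, the sheet started from $f^N$ at time $s$ converges at time $t$ to $\mathcal K_{s,t}f$, jointly with $\mathcal W^N$.*
4. *If $f_1\le\dots\le f_n$ lie in $\mathcal F$, the joint law of $\mathcal K_{s,s+t}f_1,\dots,\mathcal K_{s,s+t}f_n$ is given by (1.3).*

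The only property of $\mathbb Q$ that we use is that it is a countable subfield of $\mathbb R$. Finite-dimensional convergence therefore holds for arbitrary real parameters. We do not study the regularity of $\mathcal W$ in $(x,a,s)$.

### 2.3. Basic lemmas

The following three lemmas are proved in Section 5. The first says that a sheet uses fresh clocks wherever it does not touch an earlier sheet.

**Lemma 2.3.** *Let $h^1,\dots,h^n$ be sheets started at time $0$ from deterministic paths. On an enlarged probability space there are independent fields of site clocks $\omega^1,\dots,\omega^n$ with two properties. The sheet $h^k$ is a function of $\omega^1,\dots,\omega^k$. It is updated at $x$ by $\omega^k$ whenever $h^k(x)\notin\{h^1(x),\dots,h^{k-1}(x)\}$.*

The second is specific to TASEP.

**Lemma 2.4.** *Let $p=0$ and $n=2$ in Lemma 2.3.*

*(a) Suppose that $h^1\le h^2$, $s<t$ and $h^2_t(y)>h^1_t(y)$. Then there is an $x$ with*
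$$
h^2_s(x)>h^1_s(x)\qquad\text{and}\qquad h^2_t(y)\le h^2_s(x)+d_{\omega^2}(x,s;y,t).
$$

*(b) Let $H=h^1\vee h^2$, with no order assumed. There is a field of site clocks whose evolutions $\hat h^1,\hat h^2$ of $h^1_0,h^2_0$ satisfy $\hat h^1\vee\hat h^2=H$. Moreover, $\hat h^i_t(y)=H_t(y)$ implies $h^i_t(y)=H_t(y)$.*

**Lemma 2.5.** *If $f^N\to f\in\mathcal F$, then ASEP started from $f^N$ converges in law to $(t,y)\mapsto\mathcal L_{0,t}f(y)$, locally uniformly on $[0,\infty)\times\mathbb R$.*

## 3. Preliminaries

### 3.1. Results from the literature

Brownian motions have variance $2$ unless they are called standard. We use the following results.

**(A)** For finitely many pairs $s<t$, the functions $d^N_\omega(\cdot,s;\cdot,t)$ converge jointly in law to $\mathcal L(\cdot,s;\cdot,t)$, locally uniformly [ACH1; see also DV, DZ]. If $f^N\to f\in\mathcal F$, then at each fixed time $t$ the rescaled ASEP height converges in law to $\mathcal L_{0,t}f$, locally uniformly [MQR, ACH2].

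**(B)** For each $C_0$ there are $C,c>0$ such that, for $T\ge1$, $|X|\le C_0T^{2/3}$ and $r\ge0$,
$$
\mathbb P\big(d_\omega(0,0;X,T)\le-T/2-rT^{1/3}\big)\le Ce^{-cr}.
$$
This is part of the moderate deviation estimate for step initial data in [ACG].

**(C)** For each $T$ there is a random constant $\mathsf C$ with exponential tails such that, for all $x,y$ and $0\le s<t\le T$,
$$
\Big|\mathcal L(x,s;y,t)+\frac{(x-y)^2}{t-s}\Big|\le\mathsf C\,(t-s)^{1/3}\log^2\Big(2+\frac{2+|x|+|y|}{t-s}\Big).
$$
See [DOV, Corollary 10.7].

**(D)** On a fixed compact interval, the increments of the parabolic Airy$_2$ process have a bounded density with respect to Brownian motion [Dau]. By the scaling and shear symmetries of $\mathcal L$, this has the following consequence. Let $t-s$ range over a compact subset of $(0,\infty)$. Then the process
$$
r\mapsto\mathcal L(z+r,s;y,t)-\mathcal L(z,s;y,t),\qquad |r|\le1,
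$$
has a uniformly bounded density with respect to a two-sided Brownian motion with drift $O(1+|z-y|)$.

**(E)** Let $W_1,\dots,W_n$ be independent two-sided Brownian motions with drifts $\theta_1<\dots<\theta_n$. Put
$$
\tilde R_k(x)=W_1(x)+\sup_{x_k\le\dots\le x_2\le x}\ \sum_{j=2}^k(W_j-W_{j-1})(x_j),\qquad R_k=\tilde R_k-\tilde R_k(0).
$$
This is the stationary horizon [Bus, BSS]. It has the following properties.

- Each $R_k$ is a Brownian motion with drift $\theta_k$.
- For $i<i'$, the pair $(R_i,R_{i'})$ has the law of the case $n=2$ with drifts $\theta_i,\theta_{i'}$.
- The pair $(R_{i'}(-\cdot),R_i(-\cdot))$ has the law of the case $n=2$ with drifts $-\theta_{i'},-\theta_i$.
- Applying an independent $\mathcal L_{0,s}$ to every $R_k$, and subtracting the values at $0$, preserves the joint law.

### 3.2. Auxiliary results

**Lemma 3.1.** *Real random variables $X\le Y$ with the same law are almost surely equal. If random continuous functions $X_k\le Y_k$ converge in law to the same limit, then $Y_k-X_k\to0$ locally uniformly in probability.*

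*Proof.* For the first statement, compare $\mathbb E\arctan X$ with $\mathbb E\arctan Y$. For the second, apply the first at rational points to any subsequential limit of $(X_k,Y_k)$. ∎

By (2.1), (A) and Lemma 3.1, an $\omega$-evolution as in Lemma 2.5 converges jointly with $d^N_\omega$. Its limit is obtained from $f$ by applying the limiting landscape.

For a continuous $\varphi$ and a Brownian motion $B$ started from $0$, define the avoidance probability
$$
q(\varphi;a,R)=\mathbb P\big(B(r)\ge\varphi(r)-a\ \text{ for all }r\in[0,R]\big).
$$

**Lemma 3.2.** *(a) Let $W,W'$ be independent driftless Brownian motions, and let $Z(r)=W(r)+\max_{0\le u\le r}(W'-W)(u)$. Then $\mathbb E\,q(Z;a,R)\le Ca^2/R$.*

*(b) There is an absolute constant $c_0>0$ with the following property. Let $\varphi$ be a Brownian motion with drift $\theta$, and suppose that $\theta^2R\le1$ and $\delta=a^2/R<1$. Then $\mathbb P(q(\varphi;a,R)>\delta^{c_0})\le\delta^6$.*

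*Proof.* (a) By Pitman's theorem [Pit], $Z$ has the law of $(W+W')/2+|v|$, where $v$ is an independent standard Brownian motion in $\mathbb R^3$. Write $B-(W+W')/2=\sqrt3\,w$, so that $w$ is standard. We must bound the probability that $(w+a/\sqrt3,v)$ stays in the cone $\{\sqrt3\,w\ge|v|\}\subset\mathbb R^4$ until time $R$.

The function $3w^2-|v|^2$ is harmonic and homogeneous of degree $2$. It is positive inside the cone and vanishes on its boundary. The exit time estimate for cones [DeB] therefore gives the bound $Ca^2/R$.

(b) Let $r_k=4^ka^2$ for $0\le k<K=\lceil\log_4(1/\delta)\rceil$. Put
$$
X_k=\frac{B(r_k)}{\sqrt{2r_k}},\qquad Y_k=\frac{\varphi(r_k)-\theta r_k}{\sqrt{2r_k}}.
$$
Both are standard Gaussian sequences with correlations $2^{-|j-k|}$, whose sum over $j\in\mathbb Z$ is $3$. For such a sequence the decoupling inequality of [KLS] states that $\mathbb E\prod_k\psi_k(X_k)\le\prod_k\|\psi_k(X_0)\|_3$ for all $\psi_k\ge0$.

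Avoidance forces $X_k\ge Y_k-2$ for every $k$. With $\Phi$ the standard normal distribution function, we get $q\le\prod_k\Phi(2-Y_k)^{1/3}$. A second application of the inequality gives
$$
\mathbb E\,q^m\le\big(\mathbb E\,\Phi(2-Y_0)^m\big)^{K/3}.
$$
The right side is at most $\delta^{12}$ for a large absolute constant $m$. Markov's inequality gives the claim with $c_0=6/m$. ∎

## 4. Proof of Theorem 2.2

The family $\mathcal W^N$ is tight by (A). The theorem rests on two propositions.

**Proposition 4.1.** *For each $p\ge0$, every subsequential limit of $\mathcal W^N$ has properties (1)–(4).*

**Proposition 4.2.** *Let $\mathcal W^1$ be a subsequential limit for $p=0$, and let $\mathcal W^2$ be a subsequential limit for any $p\ge0$. Then $\mathcal W^1$ and $\mathcal W^2$ have the same law.*

*Proof of Theorems 2.2 and 1.1.* Proposition 4.2 gives convergence to a limit that does not depend on $p$, and Proposition 4.1 gives its properties. In Theorem 1.1, tightness follows from Lemma 2.5. The limit is identified by property (3), and (1.3) is proved in Proposition 4.3 below. ∎

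Section 4.1 treats ordered sheets. Sections 4.2 and 4.3 prove the two propositions.

### 4.1. The basic case of ordered sheets

**Proposition 4.3.** *Let $p\ge0$ and $f_k^N\to f_k\in\mathcal F$ for $1\le k\le n$. Assume that either $n=2$ or $f_1^N\le\dots\le f_n^N$. Let $(F^k,\mathcal L^k)_{k\le n}$ be a joint subsequential limit of the sheets and the fields $d^N_{\omega^k}$ of Lemma 2.3.*

*Then $F^1_t=\mathcal L^1_{0,t}f_1$. For $k\ge2$, rational $t>0$ and $y\in\mathbb R$, almost surely*
$$
F^{k-1}_t(y)\vee F^k_t(y)=F^{k-1}_t(y)\vee\Gamma[f_k;F^{k-1},\mathcal L^k](t,y).
$$
*This variable has the law of $\mathcal L_{0,t}(f_{k-1}\vee f_k)(y)$.*

*Proof.* The statement about $F^1$ holds because $h^1$ is an $\omega^1$-evolution. Fix $k\ge2$ and write
$$
F=F^{k-1},\quad G=F^k,\quad f=f_{k-1},\quad g=f_k,\quad \mathcal L'=\mathcal L^k,\quad \Gamma^\eta[g]=\Gamma^\eta[g;F,\mathcal L'].
$$
Then $F$ is a KPZ fixed point started from $f$, and $\mathcal L'$ is an independent landscape. By Skorokhod's theorem we may assume that countably many of the rescaled objects converge almost surely. The proof has four steps.

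**Step 1.** We show that for every $\eta>0$,
$$
\Gamma^\eta[g](t,y)\le F_t(y)\vee G_t(y). \tag{4.1}
$$

Fix rational $x$, $\rho>0$, $\Lambda>0$ and $s<s'$. Let $\psi=-\Lambda|\cdot-x|$. Suppose that
$$
G>F\ \text{ on }[s,s']\times[x-\rho,x+\rho],\qquad G_s(x)+\mathcal L'_{s,r}\psi(x\pm\rho)<G_r(x\pm\rho)\ \text{ for }r\in[s,s']. \tag{4.2}
$$
By Lemmas 2.3 and 2.5, for large $N$ the sheet $h^k$ is updated by $\omega^k$ throughout this rectangle.

Let $w$ be the $\omega^k$-evolution of the wedge whose apex lies on $h^k$ at the rescaled point $(s,x)$. Initially $w\le h^k$. The wedge lies below a lattice approximation of $G_s(x)+\psi$. Hence the second condition in (4.2) gives $w\le h^k$ on the two sides of the rectangle for large $N$. Inside the rectangle both use the same clocks, so the order persists. In the limit,
$$
G_{s'}(x')\ge G_s(x)+\mathcal L'(x,s;x',s') \tag{4.3}
$$
for $|x'-x|\le\rho$.

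Now fix a compact interval $J$. Choose a random rational $\rho\in(0,1)$ such that $F$ and $G$ oscillate by less than $\eta/4$ on all rectangles of size $\rho\times2\rho$ with times in $[0,t]$ and positions within distance $1$ of $J$. Take $\Lambda\ge2\eta/\rho$.

By (C), if $s'-s$ is below a random threshold, then $\mathcal L'_{s,r}\psi(x\pm\rho)\le-\eta$ for all $x\in J$ and $r\in[s,s']$. So (4.2) holds whenever $G_s(x)>F_s(x)+3\eta/4$. For $x,x'\in J$ with $|x'-x|>\rho$, inequality (4.3) follows directly from (C) when $s'-s$ is small. By continuity in $x$, we conclude that for all small $s'-s$,
$$
x,x'\in J\ \text{ and }\ G_s(x)\ge F_s(x)+\eta\quad\Longrightarrow\quad(4.3). \tag{4.4}
$$

Suppose that $\Gamma^\eta[g](t,y)>F_t(y)$. Consider the admissible sequences in (1.2) with $S_{2^m}>F_t(y)$. For $0<i<2^m$ they satisfy
$$
F_t(y)<g(x_0)+\mathcal L'(x_0,0;x_i,t_i)+\mathcal L'(x_i,t_i;y,t).
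$$
By (C), all their points lie in a random compact interval $J$ that does not depend on $m$. For large $m$, (4.4) and induction on $i$ give $G_{t_i}(x_i)\ge S_i$ for every $i$. This proves (4.1).

**Step 2.** In this step $p=0$, $n=2$ and $f^N\le g^N$. We show that
$$
G_t(y)\le F_t(y)\vee\Gamma[g](t,y). \tag{4.5}
$$

Fix $m$ and suppose that $G_t(y)>F_t(y)$. For large $N$, apply Lemma 2.4(a) successively on the intervals $[t_{i-1},t_i]$, going backwards in time. We obtain points $x_i^N$ whose sums $S_i^N$, formed with $g^N$ and $d^N_{\omega^2}$, are at least the rescaled heights of $h^2$ at $(t_i,x_i^N)$. These heights exceed those of $h^1$. If the points $x_i^N$ are tight, we can pass to the limit using (A) and obtain an admissible sequence with $S_{2^m}\ge G_t(y)$. Letting $m\to\infty$ then gives (4.5).

It remains to prove tightness. The $\omega^2$-evolution of $g^N$ at time $t_i$ is bounded above by $C(1+|x|)$ with $C$ tight. Indeed, up to a tight constant, $g^N$ lies below the maximum of two random walks with opposite drifts of order $N^{-1/2}$. These walks are stationary for TASEP modulo height, and TASEP preserves maxima.

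If $|x_i^N|>L$, then $S^N_{2^m}$ is at most the height at $(t,y)$ of the $\omega^2$-evolution started at time $t_i$ from a lattice approximation of
$$
C(1+|x|)-2C(L-|x|)_+ .
$$
By (A) and (C), this height tends to $-\infty$ in probability as $N\to\infty$ and then $L\to\infty$. Since $S^N_{2^m}$ is tight from below, the points $x_i^N$ are tight.

**Step 3.** We show that for every $g\in\mathcal F$,
$$
F_t(y)\vee\Gamma[g](t,y)\ \overset{d}{=}\ \mathcal L_{0,t}(f\vee g)(y). \tag{4.6}
$$
This statement involves only the law of $(F,\mathcal L')$, so we may use TASEP to prove it. Directly from (1.2),
$$
\Gamma^\eta[g+\eta]=\Gamma[g]+\eta,\qquad\Gamma[f\vee g]=\Gamma[f]\vee\Gamma[g]. \tag{4.7}
$$

Assume first that $g\ge f$. By Step 2, the left side of (4.6) stochastically dominates the right side. By (4.7) and Step 1 applied to $g+\eta$, it is stochastically dominated by $\mathcal L_{0,t}g(y)+\eta$. Letting $\eta\to0$ proves (4.6) in this case.

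Taking $g=f$ and using Lemma 3.1 gives $\Gamma[f](t,y)\le F_t(y)$ almost surely. The second identity in (4.7) now yields (4.6) for every $g$.

**Step 4.** Return to general $p$, and evaluate all functions at $(t,y)$. Let $H$ be a subsequential limit of the sheet started from $f^N\vee g^N$. Put $X_\eta=F\vee\Gamma[g-\eta]$. By (4.1), (4.7) and monotonicity,
$$
X_\eta\le F\vee G\le H,\qquad X_\eta\le F\vee\Gamma[g].
$$
As $\eta\downarrow0$, the variables $X_\eta$ increase. By (4.6), their limit has the same law as $H$ and as $F\vee\Gamma[g]$. Lemma 3.1 shows that this limit, $F\vee G$, $H$ and $F\vee\Gamma[g]$ all coincide. ∎

The last step also shows that, for every $p$, the sheet started from a maximum of two profiles has the same limit as the maximum of the two sheets.

### 4.2. Proof of Proposition 4.1

Fix $s<t$ and finitely many rational pairs $(x_i,a_i)$. We first show that
$$
\max_i\mathcal W(x_i,a_i,s;\cdot,t)\ \overset{d}{=}\ \max_i\,[a_i+\mathcal L(x_i,s;\cdot,t)]. \tag{4.8}
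$$
Let $\psi_i=a_i+\Lambda^{-1}-\Lambda|\cdot-x_i|$. Passing to a further subsequence, let $\Psi_i$ be the limit at time $t$ of the sheet started from $\psi_i$ at time $s$. By the last observation of Section 4.1, $\max_i\Psi_i$ has the law of $\mathcal L_{s,t}(\max_i\psi_i)$. Also $\Psi_i\ge\mathcal W(x_i,a_i,s;\cdot,t)$, and the difference tends to $0$ as $\Lambda\to\infty$ by Lemma 3.1. This proves (4.8).

The supremum (2.2) is an increasing limit of maxima as in (4.8). The convergence is locally uniform by Lemma 3.1, and property (1) follows. The same argument applies when $f\in\mathcal F$ is replaced by $-\infty$ on, or outside, a bounded open interval.

For (3), note that a path lies above every wedge whose apex lies below it. Hence any subsequential limit of the sheet dominates $\mathcal K_{s,t}f$. The two have the same law, so they are equal. Property (4) now follows from Proposition 4.3, because (1.3) determines the joint law inductively.

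Independence in (2) is inherited from the clocks. The same observation about wedges gives
$$
\mathcal W(x,a,s;\cdot,t)\ge\mathcal K_{r,t}\big[\mathcal W(x,a,s;\cdot,r)\big].
$$
The two sides have the same law, by (1) and the metric composition law of $\mathcal L$. So they are equal. Taking suprema over $(x,a)$ completes the proof of (2). ∎

We record one more consequence. For $b,y\in\mathbb R$ and rational $x$, define the *barrier*
$$
U(x)=\inf\{a\in\mathbb Q:\ \mathcal W(x,a,s;y,t)>b\}.
$$
The field $\mathcal W$ is nondecreasing in $a$. By (4.8),
$$
U\ \overset{d}{=}\ b-\mathcal L(\cdot,s;y,t). \tag{4.9}
$$
In particular $U$ extends continuously to $\mathbb R$. For continuous $f$, the definition (2.2) gives
$$
\mathcal K_{s,t}f(y)\le b\quad\Longleftrightarrow\quad f\le U. \tag{4.10}
$$

### 4.3. Proof of Proposition 4.2

Take $\mathcal W^1$ and $\mathcal W^2$ independent, with operators $\mathcal K^1$ and $\mathcal K^2$. By property (2), it suffices to match the laws of $(\mathcal W(x_i,a_i,s;\cdot,t))_{i\le n}$ for a single pair $s<t$. To simplify notation we take $s=0$, and we order the points so that $x_1\le\dots\le x_n$.

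Let $R_1,\dots,R_n$ be as in (E), with $\theta_i=i$. Let $A_1,\dots,A_n$ be independent standard Gaussian variables, and put $f_i=R_i+A_i$. These data are independent of both fields. The proof has five steps.

**Step 1.** Let $E$ be an event determined by the data. Fix indices $i_1,\dots,i_m$ and points $y_1,\dots,y_m$. Let $(b_1,\dots,b_m)$ be independent of everything else and uniform on a box. We claim that
$$
P(t')=\mathbb P\big(E;\ \mathcal K^2_{t',t}\mathcal K^1_{0,t'}f_{i_j}(y_j)\le b_j\ \text{ for all }j\big) \tag{4.11}
$$
does not depend on the rational time $t'\in[0,t)$. Here $\mathcal K^1_{0,0}$ is the identity. The claim is proved in Steps 2–5. We first deduce the proposition from it.

By (1) and (2), as $t'\uparrow t$ the variable $\mathcal K^2_{t',t}\mathcal K^1_{0,t'}f_i(y)$ converges in probability to $\mathcal K^1_{0,t}f_i(y)$. Since the box is arbitrary, $(\mathcal K^1_{0,t}f_i)_i$ and $(\mathcal K^2_{0,t}f_i)_i$ have the same conditional law given $E$, whenever $\mathbb P(E)>0$.

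For a large integer $\Lambda$, let $\psi_i=a_i+2\Lambda^{-1}-\Lambda|\cdot-x_i|$. Let $E$ be the event that, for every $i$,
$$
|f_i-\psi_i|\le\Lambda^{-1}\ \text{ on }[-\Lambda,\Lambda],\qquad f_i(x)\le C(1+|x|)\ \text{ on }\mathbb R.
$$
This event has positive probability for a constant $C$ that does not depend on $\Lambda$. To see this, require for a small $\eta$ that:

- each $W_j$ is within $\eta$ of $\psi_j-\psi_j(0)$ on $[-\Lambda,\Lambda]$, and $A_j$ is within $\eta$ of $\psi_j(0)$;
- to the left of $-\Lambda$, each $W_j-W_{j-1}$ exceeds its value at $-\Lambda$ by at most $\eta$;
- the increments of the $W_j$ outside $[-\Lambda,\Lambda]$ obey a fixed linear bound.

These requirements hold together with positive probability, because the drifts are increasing. The differences $\psi_j-\psi_{j-1}$ are nondecreasing. So the formula in (E) gives $R_j=W_j+O(\eta)$ on $[-\Lambda,\Lambda]$, together with the linear upper bound.

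On $E$ we have $\mathcal K^v_{0,t}f_i\ge\mathcal W^v(x_i,a_i,0;\cdot,t)$ for $v=1,2$. Conditionally on $E$, the difference tends to $0$ in probability as $\Lambda\to\infty$, by (1), (C) and Lemma 3.1. The proposition follows.

**Step 2.** Fix a rational $s\ge0$ and put $F_i=\mathcal K^1_{0,s}f_i$. Up to an additive constant, $F_i$ is a Brownian motion with drift $\theta_i$. We show that for each $i<i'$, on an enlarged space, there is a random *crossing point* $z$ such that
$$
F_i\ge F_{i'}\ \text{ on }(-\infty,z],\qquad F_i\le F_{i'}\ \text{ on }[z,\infty). \tag{4.12}
$$
Moreover, for measurable $\phi\ge0$ and $L\ge1$,
$$
\mathbb E\big[\mathbf 1_{|z|\le L}\ \phi\big(F_{i'}(z+\cdot)-F_{i'}(z)\big)\big]\le CL\,\mathbb E\,\phi(Z). \tag{4.13}
$$
Here $\phi$ is a function on $C([0,\infty))$, and $Z$ is as in Lemma 3.2(a), but with drifts $\theta_i,\theta_{i'}$. The same bound holds for $F_i(z-\cdot)-F_i(z)$, with drifts $-\theta_{i'},-\theta_i$.

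This step is where we use that $\mathcal W^1$ comes from TASEP. Apply Lemma 2.4(b) to lattice approximations of $f_i$ and $f_{i'}$, and pass to a further subsequence. We obtain a landscape $\hat{\mathcal L}$, independent of the data, and functions
$$
\hat F_i=\hat{\mathcal L}_{0,s}f_i,\qquad\hat F_{i'}=\hat{\mathcal L}_{0,s}f_{i'}.
$$
Where $\hat F_{i'}>\hat F_i$ we have $F_{i'}=\hat F_{i'}\ge F_i$. The same holds with the two indices exchanged.

By (E), the increments of $(\hat F_i,\hat F_{i'})$ have the law of those of $(W,W+M)$. Here $W,W'$ are independent two-sided Brownian motions with drifts $\theta_i,\theta_{i'}$, and
$$
M(x)=\sup_{u\le x}(W'-W)(u).
$$
Thus $D=\hat F_{i'}-\hat F_i$ is continuous and nondecreasing, and it runs from $-\infty$ to $\infty$. Given $\hat{\mathcal L}$ and the $R_k$, the increments are fixed, while $D(0)$ equals $A_{i'}-A_i$ plus a constant. Hence $D$ almost surely has a unique zero $z$, and (4.12) holds. The conditional law of $z$ is at most $C\,dD$, where $dD$ is the Stieltjes measure of $D$.

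The left side of (4.13) is therefore at most
$$
C\,\mathbb E\int_{-L}^L\phi\big((W+M)(x+\cdot)-(W+M)(x)\big)\,dM(x).
$$
On the support of $dM$ we have $M=W'-W$. The argument of $\phi$ is then the process $Z$ built from the increments of $W,W'$ after $x$. Since $M$ is adapted, optional projection turns the expectation into $\mathbb E[M(L)-M(-L)]\,\mathbb E\phi(Z)$. This gives (4.13). The bound on the left of $z$ follows from the reflection symmetry in (E).

**Step 3.** Fix a rational $t'\in(0,t)$, and divide $[0,t']$ into intervals of length $\varepsilon$. To prove the claim in Step 1, it suffices to find $c>0$ such that
$$
|P(s+\varepsilon)-P(s)|\le C\varepsilon^{1+c} \tag{4.14}
$$
uniformly over these intervals $[s,s+\varepsilon]$. Constants may depend on $t'$ and on the other fixed parameters, but not on $s$ or $\varepsilon$.

Let $F_i$ and the crossing points be as in Step 2. We refer to them, together with the data, as the *past*. Let $U_j$ be the barrier of $\mathcal W^2$ from time $s+\varepsilon$ to time $t$, associated with $(y_j,b_j)$. Write $\mathcal K^v$ for $\mathcal K^v_{s,s+\varepsilon}$. The past, these operators and the barriers can be taken independent. By (2) and (4.10),
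$$
P(s+\varepsilon)=\mathbb P(E\cap E^1),\qquad P(s)=\mathbb P(E\cap E^2),\qquad\text{where }E^v=\{\mathcal K^vF_{i_j}\le U_j\text{ for all }j\}.
$$

Let $\kappa=\min(c_0/20,1/40)$, with $c_0$ as in Lemma 3.2. Put
$$
\beta=\varepsilon^{1/3-\kappa},\qquad\rho=\varepsilon^{2/3-\kappa},\qquad R=\varepsilon^{3\kappa},\qquad L=\varepsilon^{-\kappa}.
$$
Call a quantity *negligible* if it is $O(\varepsilon^A)$ for every $A$.

Let $F_{(1)}\le\dots\le F_{(n)}$ be the pointwise order statistics of the $F_i$. Cover $[-L,L]$ by consecutive intervals $I$ of length $\rho$. Let $I^+$ be the concentric open interval of length $3\rho$. Outside an event of negligible probability, the following four statements hold for $v=1,2$.

(i) For $|y|\le L+1$ and all $x$,
$$
|F_i(x)-F_i(y)|\le\varepsilon^{-\kappa/4}\big((|x-y|+\varepsilon)^{1/2}+|x-y|\big).
$$
The same bound then holds for the $F_{(k)}$.

(ii) Each $U_j$ oscillates by at most $\beta$ on every subinterval of $[-L-1,L+1]$ of length $\rho$.

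(iii) We have $\mathcal K^vF_{i_j}(y)\le U_j(y)$ for all $j$ and all $|y|\ge L-2$.

(iv) Let $f$ be one of the $F_i$ or $F_{(k)}$. Let $f^{\rm in}$ equal $f$ on $I^+$ and $-\infty$ elsewhere. Then on $I$ we have $\mathcal K^vf=\mathcal K^vf^{\rm in}$ and $|\mathcal K^vf-f|\le\beta$.

Statement (i) is a standard Brownian estimate, and (ii) follows from (4.9) and (D). Statement (iii) holds because $\mathcal K^vF_i$ grows at most linearly, while $U_j$ grows quadratically by (4.9) and (C).

For (iv), let $f^{\rm out}$ be the complementary restriction of $f$. Then $\mathcal K^vf=\mathcal K^vf^{\rm in}\vee\mathcal K^vf^{\rm out}$. Given the past, each of the two terms has the law of the corresponding landscape evolution. Since $\rho^2/\varepsilon=\varepsilon^{1/3-2\kappa}$, estimates (i) and (C) give
$$
|\mathcal K^vf^{\rm in}-f|\le\beta\quad\text{and}\quad\mathcal K^vf^{\rm out}<f-\beta\qquad\text{on }I,
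$$
outside an event of negligible probability. A union bound over $I$ proves (iv).

**Step 4.** We now replace the sheets by ordered ones. Call $I$ *good for $i$* if $I^+$ contains no crossing point of a pair involving $i$. By (4.12), each other function then lies either below $F_i$ on all of $I^+$, or above it on all of $I^+$. Hence $F_i=F_{(k)}$ on $I^+$, for an index $k=k(i,I)$ determined by the past. Define
$$
\tilde E^v=\big\{\mathcal K^vF_{(k(i_j,I))}\le U_j\ \text{ on }I,\ \text{ for all }j\text{ and all }I\text{ good for }i_j\big\}.
$$
The functions $F_{(k)}$ are ordered. Property (4) therefore gives
$$
\mathbb P(E\cap\tilde E^1)=\mathbb P(E\cap\tilde E^2). \tag{4.15}
$$

Assume (i)–(iv). On every interval that is good for $i$, we have $\mathcal K^vF_i=\mathcal K^vF_{(k(i,I))}$. So $E^v$ implies $\tilde E^v$.

Suppose that $\tilde E^v$ holds and $E^v$ fails. Then for some $j$, writing $i=i_j$ and $U=U_j$, the inequality $\mathcal K^vF_i\le U$ fails at a point of $[-L+2,L-2]$ that does not lie in a good interval. This point is within $2\rho$ of a crossing point $z$ of a pair involving $i$.

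At most $3n$ intervals are not good for $i$. So every point of $[z-R,z+R]$ is within $C\rho$ of a good interval, and on good intervals $F_i\le U+\beta$. Using (i), (ii) and (iv), we obtain a constant $C_1$ such that
$$
|z|\le L-1,\qquad|F_i(z)-U(z)|\le C_1\beta,\qquad F_i-U\le C_1\beta\ \text{ on }[z-R,z+R]. \tag{4.16}
$$
There are finitely many choices of $j$ and of the pair. By (4.15), it remains to show that (4.16) has probability at most $C\varepsilon^{1+c}$ for each choice.

**Step 5.** Put $a=2C_1\beta$ and
$$
q_\pm=q\big(F_i(z\pm\cdot)-F_i(z);\,a,R\big).
$$
On the event (4.16),
$$
U(z\pm r)-U(z)\ge F_i(z\pm r)-F_i(z)-a\qquad\text{for }0\le r\le R. \tag{4.17}
$$

Condition on the past, and use the representation (4.9) of $U$. Given the increments of $U$, the uniform variable $b_j$ makes the middle condition of (4.16) hold with probability at most $C\beta$.

By (D), the probability of (4.17) is at most a constant times its probability for a two-sided Brownian motion with drift $O(L)$. We have $L\sqrt R=\varepsilon^{\kappa/2}$. By the Cameron–Martin formula, removing such a drift on an interval of length $2R$ costs at most a factor of $2$ and a negligible additive term. The two sides of a Brownian motion are independent, so
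$$
\mathbb P\big((4.16)\big)\le C\beta\,\mathbb E\big[\mathbf 1_{|z|\le L-1}\,q_+q_-\big]+\text{negligible}. \tag{4.18}
$$

Suppose that $i$ is the larger index of the pair. The other case is its mirror image. By (4.13), the same removal of drifts, and Lemma 3.2(a),
$$
\mathbb E\big[\mathbf 1_{|z|\le L}\,q_+\big]\le CLa^2/R\le C\varepsilon^{2/3-6\kappa}. \tag{4.19}
$$

On the other side of $z$ we do not know the local law of $F_i$, so we use a bound that holds at all points at once. Let $z'$ be the point of $\rho\mathbb Z$ nearest to $z$. On the event (i),
$$
q_-\le q\big(F_i(z'-\cdot)-F_i(z');\,a+2\beta,R\big).
$$
For small $\varepsilon$, the ratio $\delta=(a+2\beta)^2/R$ is at most $\varepsilon^{1/2}$, and there are at most $\varepsilon^{-1}$ possible values of $z'$. Lemma 3.2(b) and a union bound show that, outside an event of probability $O(\varepsilon^2)$,
$$
q_-\le\varepsilon^{c_0/2}\qquad\text{whenever }|z|\le L-1.
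$$

Combining this with (4.18) and (4.19) gives
$$
\mathbb P\big((4.16)\big)\le C\varepsilon^{1-7\kappa+c_0/2}+O(\varepsilon^2).
$$
Since $7\kappa<c_0/2$, this proves (4.14). The proof of Proposition 4.2 is complete. ∎

## 5. Appendix

### 5.1. Proof of Lemma 2.3

Let $\omega^{k,\pm}(x)$ copy $Q^\pm(x,h^k_{t-}(x))$ at those times $t$ when $h^k_{t-}(x)$ differs from $h^j_{t-}(x)$ for all $j<k$. At all other times, let it copy an auxiliary independent Poisson process of the same rate.

These choices are predictable, and no clock is copied twice at the same time. The resulting counting processes therefore have constant intensities and no common jumps. By Watanabe's characterization they are independent Poisson processes.

The sheet $h^k$ is updated at $x$ by $\omega^j$, where $j\le k$ is the least index with $h^j(x)=h^k(x)$. Both assertions follow by induction on $k$. ∎

### 5.2. Proof of Lemma 2.4

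In both parts we check that a property is preserved by each update. This suffices, because over a short time the sites at which no relevant clock rings cut $\mathbb Z$ into finite intervals.

(a) Let $v$ be the $\omega^2$-evolution started at time $s$ from
$$
\max\{h^2_s(x)-|\cdot-x|:\ h^2_s(x)>h^1_s(x)\}.
$$
If this set is empty, the two sheets agree from time $s$ on and there is nothing to prove. We claim that at all later times
$$
h^2(x)>h^1(x)\quad\Longrightarrow\quad h^2(x)\le v(x). \tag{5.1}
$$
This holds at time $s$. Two kinds of update could destroy it.

First, suppose that $\omega^2$ rings at $x$, and that $h^2(x)>h^1(x)$ afterwards. Then $h^2$ was updated by this ring, so it has a neighbor $x'$ with
$$
h^2(x')=h^2(x)+1>h^1(x)+1\ge h^1(x').
$$
By (5.1) at $x'$, the new value of $v(x)$ is at least $v(x')-1\ge h^2(x)$.

Second, suppose that $h^1(x)=h^2(x)=k$ and that only $h^1$ drops. Then $h^2$ has a neighbor $x'$ with $h^2(x')=k+1>h^1(x')$. Hence $v(x)\ge v(x')-1\ge k$.

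This proves (5.1). Since TASEP preserves maxima, $v_t(y)$ is the maximum of $h^2_s(x)+d_{\omega^2}(x,s;y,t)$ over the sites with $h^2_s(x)>h^1_s(x)$. Part (a) follows.

(b) The maximum $H$ is itself a sheet. Let $\omega(x)$ copy $Q^-(x,H_{t-}(x))$. As in Section 5.1, this is a field of site clocks, and $H$ is an $\omega$-evolution. Preservation of maxima gives $\hat h^1\vee\hat h^2=H$.

The implication in (b) holds at time $0$. Suppose that $\omega$ rings at $x$, and that $\hat h^i(x)=H(x)$ afterwards. Then some neighbor $x'$ satisfies $\hat h^i(x')=H(x')=H(x)+1$. It follows that $h^i(x')=H(x')$, and so $h^i(x)\ge H(x)$. Thus $h^i(x)=H(x)$.

Any other ring at $x$ leaves $\hat h^i$ and $H$ unchanged. It can change $h^i(x)$ only if $h^i(x)<H(x)$, and in that case $\hat h^i(x)<H(x)$ as well. ∎

### 5.3. Proof of Lemma 2.5

The statement concerns a single ASEP, so we may realize it as an $\omega$-evolution $\mathfrak h^N$. By (A), (2.1) and Lemma 3.1, it converges jointly at finitely many times. It remains to control it between these times.

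Fix a compact set of rescaled space-time. Consider the grids $8^{-j}\mathbb Z\times4^{-j}\mathbb Z$, with time as the first coordinate, for $j\ge m$ and $8^{-j}\ge N^{-3/2}$. At level $j$, consider the pairs of grid points in the compact set that are between $1$ and $16$ units apart in time and at most $4$ units apart in space. There are at most $C\,32^j$ such pairs.

By (B), the value of $d^N_\omega$ between the points of one pair is below $-2^{-j/2}$ with probability at most $C\exp(-c2^{j/2})$. With probability tending to $1$ as $m\to\infty$, uniformly in $N$, this happens for none of the pairs. Also, with probability tending to $1$ as $N\to\infty$, no relevant site is updated more than $\log^2N$ times in any microscopic time interval of length $1$.

For a point $u=(r,x)$, put
$$
u_j^-=\big(8^{-j}(\lfloor8^jr\rfloor-1),\ 4^{-j}\lfloor4^jx\rfloor\big),\qquad u_j^+=\big(8^{-j}(\lceil8^jr\rceil+1),\ 4^{-j}\lfloor4^jx\rfloor\big).
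$$
Consecutive points of each sequence form one of the pairs above. Summing (2.1) along the two sequences, down to the lattice scale, gives
$$
\mathfrak h^N(u_m^-)-C2^{-m/2}-o(1)\ \le\ \mathfrak h^N(u)\ \le\ \mathfrak h^N(u_m^+)+C2^{-m/2}+o(1).
$$

If $r<8^{-m}$, we begin the lower sequence at the first $j$ with $8^jr\ge1$, and join $u_j^-$ to time $0$ by at most one more pair. If there is no such level above the lattice scale, the bound on the number of updates applies directly. In either case $\mathfrak h^N(u_m^-)$ is replaced by a value of $f^N$ within distance $4^{-m}$ of $x$.

The heights at the finitely many grid points of level $m$ converge jointly. The initial data converge locally uniformly, and $\mathcal L_{0,t}f(y)$ is continuous up to $t=0$. Letting $N\to\infty$ and then $m\to\infty$ proves the lemma. ∎
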